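\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\N{\mathbb N}
\def\e{\varepsilon}
\def\de{\partial}
\def\FF{\mathcal F}
\def\HH{\mathcal H}
\def\UU{\mathcal U}
\def\CC{\mathcal C}
\newcommand{\An}{\operatorname{An}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\res}{\mathbin{\llcorner}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Infinitely many anisotropic minimal surfaces\\ via phase transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the anisotropic version of Yau's conjecture for an explicit, non-perturbative class of surface energies. A closed three-manifold contains infinitely many closed, smooth, embedded surfaces which are critical for a given even elliptic integrand, provided that at each point the principal radii of the Wulff shape, in suitable linear coordinates, vary at most by a factor $60$. No genericity is assumed. The proof has two new ingredients. One is a multiparameter min-max theorem for the anisotropic Allen--Cahn energy, valid for every even elliptic integrand, which yields surfaces with finitely many singular points. The other is a removable singularity theorem for stable surfaces which requires no bound on the density ratios.
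\end{abstract}

\section{Introduction}

Yau \cite{Yau} asked whether every closed Riemannian three-manifold contains infinitely many closed minimal surfaces. Building on the min-max theory of Almgren and Pitts \cite{Pitts}, Marques and Neves \cite{MN} proved this when any two closed minimal surfaces intersect. Irie, Marques, and Neves \cite{IMN} treated generic metrics, and Song \cite{Song} obtained the general case. The Allen--Cahn energy gives a second approach to min-max, initiated by Guaraco \cite{Guaraco} and extended to several parameters by Gaspar and Guaraco \cite{GG}. It led to another proof for generic metrics \cite{CM}.

Much less is known when area is replaced by an anisotropic energy, because the monotonicity formula is lost \cite{Allard74}. The existence of one closed anisotropic minimal hypersurface was conjectured by Allard \cite{Allard83}. In dimension three, De Philippis and De Rosa \cite{DPDR} constructed such a surface with at most one singular point. Together with Li \cite{DPDRL}, they removed this point by proving an upper density bound for their one-parameter construction. Index and multiplicity in the one-parameter theory are studied by Jiao and Zou \cite{JZ}. The recent anisotropic Michael--Simon inequality and Allard theorem \cite{FT,DFT} give lower density bounds and partial regularity, but no upper density bound. To our knowledge, there was so far no anisotropic version of Yau's conjecture, even for integrands close to area.

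Our starting point is the work of De Rosa and Pigati \cite{DRP}, who constructed a stationary integral varifold by min-max for the anisotropic Allen--Cahn energy. Their key observation is that stability bounds the \emph{isotropic} first variation, so that the isotropic monotonicity formula becomes available. We use their energy and a quantitative form of this observation.

Let $(M^3,g)$ be closed and connected. An \emph{integrand} is a function $F:TM\to[0,\infty)$, smooth off the zero section, such that each $F_x$ is a norm and $D^2F_x(\nu)$ is positive definite on $\nu^\perp$. A surface is \emph{$F$-minimal} if it is critical for
\[
\FF(\Gamma):=\int_\Gamma F(x,\nu_x)\,d\HH^2(x).
\]
We say that $F$ is \emph{$\kappa$-pinched at $x$} if, for some scalar product on $T_xM$, the eigenvalues of $D^2F_x(\nu)|_{\nu^\perp}$ lie in one interval $[\lambda,\kappa\lambda]$ for all unit vectors $\nu$. These eigenvalues are the principal radii of the Wulff shape. The scalar product need not be related to $g$, nor depend continuously on $x$. We say that $F$ is $\kappa$-pinched if this holds at every point. For instance, the cubic anisotropy $1+c(\nu_1^4+\nu_2^4+\nu_3^4)$ has eigenvalues in $[1-3c,1+5c]$ for $c\ge0$. It is therefore $60$-pinched for $0\le c\le0.31$, and it ceases to be elliptic at $c=1/3$.

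Our first result replaces the missing upper density bound (see Theorem \ref{thm:rem}).

\begin{theorem}\label{intro:rem}
Let $F$ be $60$-pinched at $x_0$. Let $\Gamma$ be a stable $F$-minimal surface of finite area, properly embedded in a punctured ball centered at $x_0$. Then $\Gamma$ extends smoothly across $x_0$.
\end{theorem}

The second result concerns the widths $\omega_p$ of the anisotropic Allen--Cahn energy, defined in Section \ref{sec:minmax}. They satisfy $cp^{1/3}\le\omega_p\le Cp^{1/3}$.

\begin{theorem}\label{intro:minmax}
Let $F$ be any integrand and $p\ge1$. There are a finite set $Z\subset M$, a smooth $F$-minimal surface $\Gamma$ properly embedded in $M\setminus Z$, and a locally constant function $k:\Gamma\to\{1,2,\dots\}$ with $\int_\Gamma kF(x,\nu_x)\,d\HH^2=\omega_p$. If $F$ is $60$-pinched, one can take $Z=\emptyset$.
\end{theorem}

These two results lead to our main theorem.

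\begin{theorem}\label{intro:yau}
If $F$ is $60$-pinched, then $M$ contains infinitely many distinct closed, connected, smooth, embedded $F$-minimal surfaces.
\end{theorem}

\begin{remark}
We do not prove Theorem \ref{intro:yau} for all integrands. Pinching enters only in the first step of the proof of Theorem \ref{thm:rem}, and we do not know whether it is needed there. Remark \ref{rem:beta} gives a weaker sufficient condition. Dimension three is natural for a smooth statement, since anisotropic minimizers can be singular in $\R^4$ \cite{Morgan}.
\end{remark}

We now describe the proofs. Near an isolated singularity, stationarity and John's theorem give $\int_\Gamma|x|^{-1.46}<\infty$. Hence stability can be tested with $\varphi=\min\{(|x|/s)^\gamma,1\}$ for $\gamma=0.27$. This bounds $\int H^2\varphi^2$ by a multiple of $\int|\nabla\varphi|^2$, where $H$ is the isotropic mean curvature. Conversely, the isotropic monotonicity identity bounds $\int|\nabla\varphi|^2$ by $\frac\gamma{16}\int H^2\varphi^2$, up to a constant. Under the pinching assumption the two bounds close, and the total curvature is finite.

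For Theorem \ref{intro:minmax} we do not use critical points of the Allen--Cahn energy. We carry out the combinatorial argument of Pitts \cite{Pitts} in $H^1$ and obtain a limit of energy measures which is almost minimizing in small annuli; compare Dey \cite{Dey} for the relation between the two isotropic theories. We then minimize the energy plus a penalization of the distance between energy measures, in the spirit of the selection principle of Cicalese and Leonardi \cite{CL}. This exhibits the limit measure itself as a limit of smooth, almost stable surfaces, so no replacements have to be glued.

Theorem \ref{intro:yau} then follows the strategy of \cite{MN,Song}. The core, the cylindrical ends, and the counting argument are due to Song. The steps of his proof which rely on monotonicity need other arguments. The main one is Lemma \ref{lem:noentry}, where stability again gives access to the isotropic theory.

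\section{Preliminaries}

\subsection{Terminology}
In Sections 2--5, $(N^3,g)$ is compact and connected, possibly with boundary, and $N^\circ$ is its interior. Surfaces are smooth, embedded, and without boundary. Convergence of measures is weak convergence.

We write $\An(x,r',r):=\{r'<\operatorname{dist}(x,\cdot)<r\}$, where $x\in N^\circ$, $r'>0$, and $r$ is smaller than the injectivity radius at $x$ and the distance to $\de N$. An $L$-tuple of concentric annuli $\An(x,r_i',r_i)$ is \emph{admissible} if $3r_{i+1}<r_i'$ for all $i<L$.

\subsection{Anisotropic energies}
From now on $F$ acts on covectors, and we fix a smooth positive density $m$, which in the introduction is $\operatorname{vol}_g$. A rectifiable set $\Gamma$ with unit conormal $\nu$ carries the measure
\[
\FF_\Gamma:=F(\nu)\,\frac{dm}{d\operatorname{vol}_g}\,\HH^2\res\Gamma,
\]
of total mass $\FF(\Gamma)$. This measure does not depend on $g$, and it does not change if $(F,m)$ is replaced by $(F/h,hm)$. For a set $\Omega$ of finite perimeter, $\FF_{\de\Omega}$ refers to the reduced boundary in $N^\circ$.

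In a chart we have $\FF(\Gamma)=\int_\Gamma\Phi(x,\nu)\,d\HH^2$, where $\Phi=\frac{dm}{dx}F$ and all geometric quantities are Euclidean. Let $S$ be the shape operator, with eigenvalues $k_1,k_2$, and set $H:=k_1+k_2$, $K:=k_1k_2$, and $A:=D_\nu^2\Phi|_{\nu^\perp}$. An $F$-minimal surface satisfies
\begin{equation}\label{firstvar}
\int_\Gamma\big[\Phi\operatorname{div}X-\langle D_\nu\Phi,DX^\top\nu\rangle+D_x\Phi\cdot X\big]=0
\end{equation}
for compactly supported $X$. Equivalently, $\tr(AS)$ equals a bounded function of $(x,\nu)$. In a principal frame this reads
\begin{equation}\label{EL}
b_1k_1+b_2k_2=O(1),
\end{equation}
where $b_1,b_2>0$ are the diagonal entries of $A$. Multiplying by $k_1/b_2+k_2/b_1$, we get
\begin{equation}\label{qc}
|S|^2\le-CK+C.
\end{equation}
The second variation in the direction $\varphi\nu$ has the form (see e.g.\ \cite{White91,DPDR})
\begin{equation}\label{secondvar}
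Q(\varphi)=\int_\Gamma A(\nabla\varphi,\nabla\varphi)+\big(K\tr A+O(1+|S|)\big)\varphi^2.
\end{equation}
Since $F$ is even, the coefficients do not depend on the sign of $\nu$. Thus $Q$ is defined on functions even if $\Gamma$ is one-sided.

We call $\Gamma$ \emph{almost stable} in an open set $U$ if $Q(\varphi)\ge-\int_\Gamma\varphi^2$ for all $\varphi\in C_c^\infty(\Gamma\cap U)$, where normals and integrals refer to $g$. In a chart the same inequality holds with another constant on the right. By \eqref{qc} it implies
\begin{equation}\label{stab}
\int_\Gamma|S|^2\varphi^2\le C\int_\Gamma(|\nabla\varphi|^2+\varphi^2).
\end{equation}

We use the following known facts.
\begin{itemize}
\item[(F1)] Suppose that $\FF_{\de\Omega}(B_r)\le\FF_{\de\Omega'}(B_r)+Cr^3$ for all small balls $B_r$ in an open set and all $\Omega'$ with $\Omega\Delta\Omega'\Subset B_r$. Then $\de\Omega$ is a $C^{1,\alpha}$ surface there. Indeed, blow-ups minimize a constant integrand in $\R^3$, so they are smooth \cite{ASS}, and the $\e$-regularity theorem of \cite{Bombieri,DS} applies at every point.
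\item[(F2)] If the support of an $F$-stationary varifold lies on one side of a connected two-sided $F$-minimal surface and touches it, then it contains that surface \cite{SW}.
\item[(F3)] Let $V$ be an integral $2$-varifold in an open subset of $\R^3$ whose isotropic first variation is given by $H\in L^2(\|V\|)$. For $\sigma<\rho$ and balls centered at $0$ in this set,
\[
\frac{\|V\|(B_\sigma)}{\sigma^2}+\int_{B_\rho}\frac{|x^\perp|^2}{|x|^4}\,d\|V\|\le C\frac{\|V\|(B_\rho)}{\rho^2}+C\int_{B_\rho}|H|^2\,d\|V\|.
\]
Moreover, the density of $V$ is at least $1$ at every point of its support. See \cite[Section 1]{Simon} and \cite[Appendix A]{KS}.
\end{itemize}

We also need a lower area bound, which follows from the classical tube argument.

\begin{lemma}\label{lem:lower}
Let $r\le1$ and let $\Gamma\ni x$ be $F$-minimal and properly embedded in a coordinate ball $B_{2r}(x)$. Then $\HH^2(\Gamma\cap B_{2r}(x))\ge cr^2$, where $c>0$ depends only on the constants in \eqref{EL}.
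\end{lemma}

\begin{proof}
Each $y\in B_r(x)$ has a nearest point $z\in\Gamma\cap B_{2r}(x)$. Thus $y=z+t\nu(z)$ with $|t|<r$ and $tk_i(z)\le1$. By \eqref{EL} we have $|tk_i(z)|\le C$, so the Jacobian of $(z,t)\mapsto z+t\nu(z)$ is bounded at these pairs. The area formula gives $|B_r|\le Cr\,\HH^2(\Gamma\cap B_{2r}(x))$.
\end{proof}

\subsection{Anisotropic Allen--Cahn}
Let $W(u):=\frac9{32}(1-u^2)^2$, so that $\int_{-1}^1\sqrt{2W}=1$. Following \cite{DRP}, we set
\[
\mu_\e(u):=\Big[\frac\e2F(du)^2+\frac{W(u)}\e\Big]m,\qquad E_\e(u):=\mu_\e(u)(N),
\]
and we work in $\UU:=\{u\in H^1(N):|u|\le1\}$. We write $v_j\to\Omega$ if $v_j\to2\cdot1_\Omega-1$ in $L^1$. The $\Gamma$-convergence of $E_\e$ to $\FF$ (see \cite{Bouchitte} and \cite[Theorem 4.1]{DRP}) will be used in the following form. Let $\e_j\to0$ and $v_j\in\UU$.
\begin{itemize}
\item[(G1)] If $E_{\e_j}(v_j)$ is bounded, then along a subsequence $v_j\to\Omega$ and $\mu_{\e_j}(v_j)\to\lambda\ge\FF_{\de\Omega}$.
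\item[(G2)] Suppose further that $B\Subset N^\circ$ is a small ball with $\lambda(\de B)=0$, and that $\Omega'$ has finite perimeter and $\Omega'\Delta\Omega\Subset B$. Then there are $v_j'\in\UU$, equal to $v_j$ outside $B$, such that $v_j'\to\Omega'$ and
\[
\mu_{\e_j}(v_j')\to\lambda\res(N\setminus B)+\FF_{\de\Omega'}\res B.
\]
\end{itemize}
The second statement is the usual gluing. One interpolates between $v_j$ and a recovery sequence for $\Omega'$ in a layer of width $\e_j$, chosen by averaging inside a thin shell next to $\de B$. The cost is controlled by the energies in the shell and the $L^2$ distance between the two functions, since $W(tu+(1-t)v)\le CW(u)+C|u-v|^2$.

\section{Uniform bounds for almost stable surfaces}

The following compactness statement is essentially due to White \cite{White91}.

\begin{proposition}\label{prop:cpt}
Let $F_j\to F$ smoothly in an open set $U$. Let $\Gamma_j$ be $F_j$-minimal, properly embedded and almost stable in $U$, with locally bounded areas. Then a subsequence converges smoothly, with locally constant finite multiplicity, to a properly embedded $F$-minimal surface which is almost stable in $U$.
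\end{proposition}

\begin{proof}
By \eqref{stab}, $\int_{\Gamma_j}|S|^2$ is locally bounded. By (F3), $\HH^2(\Gamma_j\cap B_r)\le Cr^2$ for small balls centered in a given compact set.

Suppose that the curvatures are not locally bounded. Point selection and Schauder estimates then produce a complete, non-flat, properly immersed surface in $\R^3$ with quadratic area growth. It satisfies $\int|S|^2\varphi^2\le C\int|\nabla\varphi|^2$ for all $\varphi\in C_c^\infty(\R^3)$. Logarithmic cut-off functions give $S=0$, a contradiction.

Hence a subsequence converges smoothly. The limit is embedded by the strong maximum principle. It is almost stable, since test functions can be lifted to the sheets of $\Gamma_j$.
\end{proof}

Next we study an isolated singularity. We write $r=|x|$.

\begin{lemma}\label{lem:john}
Let $F$ be any integrand. Let $\Gamma$ be $F$-minimal, of finite area, and properly embedded in a punctured coordinate ball centered at $0$. Then $\int_\Gamma r^{-1.46}<\infty$.
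\end{lemma}

\begin{proof}
The claim is invariant under linear changes of coordinates. By John's theorem we may assume that $|\xi|\le c\,\Phi(0,\xi)\le\sqrt3|\xi|$ for some $c>0$. Hence $|D_\nu\Phi|\le(\sqrt3+O(r))\Phi$ at unit covectors.

Let $e:=x/r$. The least eigenvalue of the symmetric part of $\nu\otimes D_\nu\Phi$ is $\frac12(\Phi-|D_\nu\Phi|)$. Therefore
\[
\Phi-(\nu\cdot e)(D_\nu\Phi\cdot e)\le\Big(\frac{1+\sqrt3}2+O(r)\Big)\Phi.
\]
For $X=f(r)x$ with $f\ge0\ge f'$, the integrand in \eqref{firstvar} is thus at least
\[
\Phi\Big[(2-Cr)f+\Big(\frac{1+\sqrt3}2+Cr\Big)rf'\Big].
\]
Take $f=\chi\max\{r,s\}^{-d}$, where $d=1.46$, $s<R/2$, and $\chi\in C_c^\infty(B_R)$ is a radial cut-off equal to $1$ on $B_{R/2}$. This field is allowed in \eqref{firstvar}, since cutting it off in $B_\rho$ costs $O(\HH^2(\Gamma\cap B_\rho))\to0$.

We have $d(1+\sqrt3)/2<2$. So for small $R$ the integrand is at least $c\max\{r,s\}^{-d}$ in $B_{R/2}$. The contribution of $B_R\setminus B_{R/2}$ does not depend on $s$. We conclude by letting $s\to0$.
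\end{proof}

\begin{theorem}\label{thm:rem}
In the setting of Lemma \ref{lem:john}, suppose that $F$ is $60$-pinched at $0$ and that $\Gamma$ is almost stable in the punctured ball. Then the closure of $\Gamma$ is a smooth embedded $F$-minimal surface near $0$.
\end{theorem}

\begin{proof}
\emph{Step 1: finite total curvature.} Let $\kappa=60$. Choose coordinates and normalize $\Phi$ so that the eigenvalues of $A$ at $x=0$ lie in $[1,\kappa]$. By \eqref{EL} we can write $k_1=b_2k+O(1)$ and $k_2=-b_1k+O(1)$. Then
\[
H^2=(b_1-b_2)^2k^2+O(1+|k|),\qquad -K\tr A=b_1b_2(b_1+b_2)k^2+O(1+|k|).
\]
On $[1,\kappa]^2$, the maximum of $\frac{(b_1-b_2)^2}{b_1b_2(b_1+b_2)}$ is $\frac{(\kappa-1)^2}{\kappa(\kappa+1)}$. Also $A(\nabla\varphi,\nabla\varphi)\le(\kappa+O(r))|\nabla\varphi|^2$ and $\frac{(\kappa-1)^2}{\kappa+1}<57.1$. We absorb the terms linear in $|k|$ by Young's inequality. Then \eqref{secondvar} and almost stability give, for small $R$,
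\begin{equation}\label{sharp}
\int_\Gamma H^2\varphi^2\le58\int_\Gamma|\nabla\varphi|^2+C\int_\Gamma\varphi^2
\end{equation}
for Lipschitz $\varphi$ with compact support in $B_R\setminus\{0\}$.

Let $\gamma=0.27$, let $\chi$ and $s$ be as in the previous proof, and set
\[
\varphi:=\chi\min\{(r/s)^\gamma,1\},\qquad D_s:=\int_{\Gamma\cap B_s}|\nabla\varphi|^2=\gamma^2\int_{\Gamma\cap B_s}\frac{\varphi^2|\nabla r|^2}{r^2}.
\]
Since $2-2\gamma=1.46$, Lemma \ref{lem:john} gives $\int_\Gamma\varphi^2r^{-2}<\infty$. Thus $D_s<\infty$, and the errors produced by a cut-off near $0$ tend to zero. We may therefore use $\varphi$ in \eqref{stab} and \eqref{sharp}, and we may use $X:=\varphi^2x/r^2$ in the isotropic identity $\int\operatorname{div}_\Gamma X=-\int\vec H\cdot X$.

In $B_{R/2}$ we have
\begin{align*}
\operatorname{div}_\Gamma X&=2\gamma\frac{\varphi^2|\nabla r|^2}{r^2}1_{B_s}+2\frac{\varphi^2(1-|\nabla r|^2)}{r^2},\\
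|\vec H\cdot X|&\le\frac{H^2\varphi^2}8+2\frac{\varphi^2(1-|\nabla r|^2)}{r^2}.
\end{align*}
Hence, with constants independent of $s$,
\[
\frac2\gamma D_s\le\frac18\int_\Gamma H^2\varphi^2+C\le\frac{58}8D_s+C.
\]
Since $2/\gamma>7.4$ and $58/8=7.25$, the numbers $D_s$ are bounded. Letting $s\to0$ in \eqref{stab}, we obtain $\int_{\Gamma\cap B_{R/2}}|S|^2<\infty$.

\emph{Step 2: the ends.} The rest of the proof is classical; compare \cite{White87}. Since $\HH^2(\Gamma\cap B_\rho)=o(\rho)$, the isotropic first variation of $\Gamma$ is given by $\vec H\in L^2$ also across $0$. By (F3), $\Gamma$ has bounded density ratios at $0$ and $\int|x^\perp|^2r^{-4}<\infty$.

By Proposition \ref{prop:cpt}, the dilations $\Gamma/\rho$ subconverge smoothly in $\R^3\setminus\{0\}$ as $\rho\to0$. Each limit is embedded and satisfies $S=0$ and $x^\perp=0$, so it is empty or a plane through $0$. Thus $r|S|\to0$ and $|x^\perp|/r\to0$. It follows that near $0$ the surface $\Gamma$ is a finite union of annuli transversal to the spheres $\de B_\rho$. Each annulus meets $\de B_\rho$ in a simple closed curve close to a great circle.

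\emph{Step 3: decay.} Let $\Gamma'$ be one of these annuli. Set
\[
\mathcal T(\rho):=\int_{\Gamma'\cap B_\rho}|S|^2,\qquad l(\rho):=\int_{\Gamma'\cap\de B_\rho}|S|.
\]
The Gauss image of $\Gamma'\cap\de B_\rho$ is a closed curve of length at most $l(\rho)=o(1)$. It encloses a signed area $\sigma(\rho)=O(l(\rho)^2)$. By Stokes' theorem, with suitable orientations, $\sigma(\rho)$ and $\int_{\Gamma'\cap B_\rho}K$ have the same derivative. Both tend to $0$ with $\rho$, so they agree. Now \eqref{qc}, Cauchy--Schwarz and the coarea formula give
\[
\mathcal T(\rho)\le Cl(\rho)^2+C\rho^2\le C\rho\,\mathcal T'(\rho)+C\rho^2.
\]
Hence $\mathcal T(\rho)\le C\rho^{2\alpha}$ for some $\alpha\in(0,1)$.

At each scale $\Gamma'$ is a graph with small gradient. Interior estimates for the differentiated equation give $|S|\le Cr^{\alpha-1}$. So $\nu$ is H\"older continuous up to $0$, and $\Gamma'\cup\{0\}$ is a $C^{1,\alpha}$ graph. It is a weak solution across $0$, hence smooth. Two such graphs meeting only at $0$ would violate the strong maximum principle, so there is at most one.
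\end{proof}

\begin{remark}\label{rem:beta}
Suppose that $|DF_x|\le\beta F_x$ on the unit sphere of some scalar product. Then Lemma \ref{lem:john} holds with every exponent $d<4/(1+\beta)$. So Step 1, and with it all our results, only needs
\[
\frac{(\kappa-1)^2}{\kappa+1}\cdot\frac{\beta-1}{\beta+1}<16
\]
at each point. The choice $\beta=\sqrt3$ is always possible, and $\kappa$ may be arbitrarily large if $\beta$ is close to $1$.
\end{remark}

\section{Existence of almost minimizing measures via min-max}\label{sec:minmax}

Let $Y$ be a finite simplicial complex of dimension $p$ with a free simplicial involution $y\mapsto-y$. Let $w_1\in H^1(Y/\pm;\mathbb Z_2)$ be the class of the double cover. A \emph{$p$-sweepout} is an odd continuous map $\gamma:Y\to\UU$ from such a complex with $w_1^p\ne0$. We define
\[
c_p(\e):=\inf_\gamma\max_YE_\e\circ\gamma,\qquad\omega_p=\omega_p(N):=\liminf_{\e\to0}c_p(\e).
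\]
Restriction to the $p$-skeleton is injective on $H^p$, so $\omega_p\le\omega_{p+1}$. The next two lemmas adapt standard arguments \cite{Guth,MN,GG}.

\begin{lemma}\label{lem:LS}
Let $\gamma$ be a $(p+1)$-sweepout, $I:\UU\to\R$ odd and continuous, and $\delta>0$. Then $\gamma$ restricts to a $p$-sweepout on which $|I\circ\gamma|<\delta$.
\end{lemma}

\begin{proof}
After a fine subdivision, let $Y'$ be the union of the closed simplices meeting $\{I\circ\gamma=0\}$, and let $Y''$ be the union of the others. The double cover is trivial on $Y''$. Since $w_1^{p+1}\ne0$, we must have $w_1^p\ne0$ on $Y'$. We take the $p$-skeleton of $Y'$.
\end{proof}

\begin{lemma}\label{lem:growth}
Let $\mathbb S^p$ be the unit sphere of real polynomials of degree at most $p$. For $\e\in(0,1)$ there is a $p$-sweepout $\mathbb S^p\ni P\mapsto u_P$ with $|\nabla u_P|\le C/\e$ and $E_\e(u_P)\le Cp^{1/3}$. Moreover, $cp^{1/3}\le\omega_p\le Cp^{1/3}$.
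\end{lemma}

\begin{proof}
For the construction we may assume that $N$ is closed, by embedding it in its double. Split $N$ into a number of pieces comparable to $p$, each uniformly bi-Lipschitz to a cube of side $p^{-1/3}$. On the $i$-th piece let $f$ be the first coordinate, rescaled to have range $(i,i+1)$. The function $\chi_P:=\operatorname{sgn}P(f)$ is odd and $L^1$-continuous in $P$. Its jump set consists of faces of the pieces and at most $p$ slices, so $|D\chi_P|(N)\le Cp^{1/3}$.

Set $u_P:=e^{\e^2\Delta}\chi_P$. Then
\[
|\nabla u_P|\le C/\e,\qquad\int|\nabla u_P|+\frac1\e\int|u_P-\chi_P|\le C|D\chi_P|(N).
\]
Since $W(u_P)\le C|u_P-\chi_P|$, the energy bound follows.

For the lower bound, take $p$ disjoint balls of radius $cp^{-1/3}$. Applying Lemma \ref{lem:LS} $p$ times, we find in every $p$-sweepout a function whose integral on each ball is smaller than $\e$ in absolute value. We conclude by (G1) and the relative isoperimetric inequality.
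\end{proof}

Fix $p$ and write $\omega=\omega_p$. An \emph{optimal sequence} consists of $\e_k\to0$ and $p$-sweepouts $\gamma_k$ with $\max E_{\e_k}\circ\gamma_k\to\omega$. Its \emph{critical set} $\CC$ is the set of subsequential limits of measures $\mu_{\e_k}(\gamma_k(y_k))$ which have mass $\omega$. It is nonempty and compact.

Choose smooth functions $f_1=1,f_2,\dots$ with dense span in $C^0(N)$. Choose $c_i>0$ such that $\sum c_i\|f_i\|_{C^l}^2<\infty$ for every $l$ and $\sum c_i\|f_i\|_{C^1}^2\le c_0$. The small constant $c_0$ will be fixed in Section \ref{sec:reg}, depending on $N$, $F$ and $\omega$. The distance
\[
d(\lambda,\lambda')^2:=\sum_ic_i\Big(\int f_i\,d(\lambda-\lambda')\Big)^2
\]
induces the weak topology on nonnegative measures.

We consider two kinds of deformations. First, let $X$ be a smooth vector field whose flow $T_t^X$ maps $N$ into itself for $t\ge0$. Let $F_t,m_t$ be the push-forwards of $F,m$ under this flow, and set
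\[
\beta_X(x):=\de_t\frac{dm_t}{dm}(x)\Big|_{t=0}+\max_{\xi\ne0}\Big(\de_t\frac{F_t(x,\xi)^2}{F(x,\xi)^2}\Big|_{t=0}\Big)^+.
\]
This function is continuous in $x$ and sublinear in $X$. A change of variables gives, for $t\|X\|_{C^2}$ small,
\begin{equation}\label{flow}
E_\e(u\circ T_t^X)\le E_\e(u)+t\int\beta_X\,d\mu_\e(u)+Ct^2\|X\|_{C^2}^2E_\e(u).
\end{equation}
A finite measure $\mu$ is \emph{tight} if $\int\beta_X\,d\mu\ge0$ for all such $X$.

A tight measure has no atoms in $N^\circ$. Indeed, in a chart take $X=\chi(x/\rho)x$, where $\chi\in C_c^\infty(B_1)$ equals $1$ near $0$. Then $\beta_X(0)=-3+2=-1$ and $\beta_X\le C$. So $\mu(\{0\})\le C\mu(B_\rho\setminus\{0\})\to0$.

Second, let $U\Subset N^\circ$ be open. A \emph{$(\delta,\eta)$-path for $u$ in $U$} is a continuous path $(u_t)_{t\in[0,1]}$ in $\UU$ such that
\[
u_0=u,\quad u_t=u\text{ outside }U,\quad E_\e(u_t)\le E_\e(u)+\delta,\quad E_\e(u_1)\le E_\e(u)-\eta.
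\]
A measure $\mu$ is \emph{reducible in $U$} if there is $\eta>0$ with the following property: for every $\delta>0$ and all sufficiently small $\e$, each $u\in\UU$ with $d(\mu_\e(u),\mu)<\eta$ admits a $(\delta,\eta)$-path in $U$. This is an open condition on $\mu$. If it fails, $\mu$ is \emph{almost minimizing in $U$}.

\begin{proposition}\label{prop:pitts}
Let $L:=3^{2p+1}$. The critical set of any optimal sequence contains a tight measure which is almost minimizing in at least one annulus of every admissible $L$-tuple.
\end{proposition}

\begin{proof}
Let $O$ be the open set of measures which are reducible in all annuli of some admissible $L$-tuple. Suppose that no measure in the compact set $\CC\setminus O$ is tight.

\emph{Step 1: tightening.} There are finitely many fields $X_i$ and continuous functions $\psi_i$ on the space of measures, with values in $[0,1]$, such that $\sum\psi_i>0$ on $\CC\setminus O$ and $\int\beta_{X_i}\,d\lambda\le-c<0$ whenever $\psi_i(\lambda)>0$. Replace each $u=\gamma_k(y)$ by $u\circ T_t^X$, where $X:=\sum\psi_i(\mu_{\e_k}(u))X_i$ and $t>0$ is small and fixed. This operation is odd and continuous. By \eqref{flow} it lowers the energy by at least $\frac{ct}2\sum\psi_i$. So the new sequence is optimal.

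Consider a subsequence along which the new energies tend to $\omega$. Then the old energies tend to $\omega$ too, and $\sum\psi_i\to0$. The flows tend to the identity and no energy is lost through $\de N$ in the limit. Thus the old and new measures have the same limits, and these lie in $O$. We may therefore assume that $\CC\subset O$.

\emph{Step 2: choice of the annuli.} By compactness there are $\eta,\tau>0$ and finitely many admissible $L$-tuples with the following property. For every $\delta>0$ and large $k$, each $\gamma_k(y)$ with energy at least $\omega-\tau$ admits a $(\delta,\eta)$-path in every annulus of one of these tuples. Fix $\delta:=\min\{\eta,\tau\}/(4L)$ and a large $k$, and write $\gamma=\gamma_k$ and $E=E_{\e_k}$.

Embed $Y/\pm$ in $\R^{2p+1}$ and take a grid of small mesh $h$. For a grid point $v$, let $Q_v$ be the open cube of side $2h$ centered at $v$. Choose $t_v\in C_c(Q_v;[0,1])$ equal to $1$ on the concentric cube of side $h$. Each $Q_v$ meets fewer than $L$ others. For small $h$, the preimage of $Q_v$ in $Y$ splits into two separated sets $\pm Y_v$ of small diameter. We \emph{mark} $v$ if $E(\gamma(y_v))\ge\omega-\tau$ for some $y_v\in Y_v$, and we assign to $v$ a corresponding tuple.

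We now select one annulus $U_v$ for each marked $v$, so that overlapping cubes receive disjoint annuli. Among the remaining annuli of all untreated marked points, take one with the least outer radius $r$ and assign it to its point. Then discard, for each untreated neighbor, the annuli which meet it. Two remaining annuli of a neighbor are at distance greater than $2r$ from each other, so at most one is discarded. Hence no point runs out of annuli.

\emph{Step 3: the competitor.} Let $\gamma(y_v)+w_v(t)$ be a $(\delta,\eta)$-path in $U_v$. Define $\gamma'(y)$ as the truncation to $[-1,1]$ of
\[
\gamma(y)+\sum_{v\text{ marked}}\pm w_v(t_v(y)),
\]
with the sign determined by $y\in\pm Y_v$. This is a $p$-sweepout.

At each $y$ at most $L$ terms are nonzero. They live in disjoint annuli, so their effects on the energy add up. The functions $w_v(t)$ are bounded in $H^1\cap L^\infty$ independently of $h$, and $E$ is Lipschitz on bounded subsets of this space. So for small $h$ each term raises the energy by at most $2\delta$, and a term with $t_v(y)=1$ lowers it by at least $\eta-\delta$.

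If $E(\gamma(y))\ge\omega-\tau$, then $t_v(y)=1$ for some marked $v$. In all cases we obtain
\[
E(\gamma'(y))\le\max\{\omega-\tau,\ \max E\circ\gamma-\eta\}+2L\delta.
\]
For large $k$ this contradicts the definition of $\omega$.
\end{proof}

\section{Regularity of the limit measure}\label{sec:reg}

\begin{proposition}\label{prop:reg}
Let $\mu$ have mass $\omega$ and be almost minimizing in an open set $U\Subset N^\circ$. For small $\eta>0$ there are a set $\Omega_\eta\subset N$ of finite perimeter, a measure $\lambda_\eta\ge\FF_{\de\Omega_\eta}$, and a smooth function $h_\eta>0$ such that:
\begin{enumerate}
\item[(i)] $\lambda_\eta\to\mu$, and $h_\eta\to1$ smoothly, as $\eta\to0$;
\item[(ii)] $\lambda_\eta=\FF_{\de\Omega_\eta}$ in $U$;
\item[(iii)] $\de\Omega_\eta\cap U$ is a smooth $h_\eta F$-minimal surface, almost stable in $U$.
\end{enumerate}
In particular $\mu\res U=k\FF_\Gamma$, where $\Gamma$ is $F$-minimal, properly embedded and almost stable in $U$, and $k$ is a locally constant positive integer.
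\end{proposition}

\begin{proof}
The last assertion follows from (i)--(iii) and Proposition \ref{prop:cpt}.

Fix a small $\eta$. There are $\delta\in(0,1)$, $\e_j\to0$, and $u_j\in\UU$ with $d(\mu_{\e_j}(u_j),\mu)<\eta$ which admit no $(\delta,\eta)$-path in $U$. We may assume that $E_{\e_j}(u_j)\le\omega+1$ and $\mu_{\e_j}(u_j)\to\mu'$. Define
\[
J_j(\lambda):=\lambda(N)+d(\lambda,\mu_{\e_j}(u_j))^2,\qquad J(\lambda):=\lambda(N)+d(\lambda,\mu')^2.
\]
We abbreviate $J_j(\mu_{\e_j}(v))$ to $J_j(v)$. If $c_0$ is small, the squared distances above are $\frac12$-Lipschitz in total variation on measures of mass at most $\omega+3$. For such measures, and $\lambda_\pm\ge0$,
\begin{equation}\label{lip}
J(\lambda+\lambda_+-\lambda_-)\le J(\lambda)+\tfrac32\lambda_+(N)-\tfrac12\lambda_-(N).
\end{equation}
The same holds for $J_j$.

\emph{Step 1: penalized minimization.} Let $\mathcal R_j$ be the set of functions which can be reached from $u_j$ by a path in $\UU$ that is constant outside $U$ and satisfies $J_j\le E_{\e_j}(u_j)+\delta$. Choose $v_j\in\mathcal R_j$ with
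\[
J_j(v_j)\le\min\Big\{E_{\e_j}(u_j),\ \inf_{\mathcal R_j}J_j+\frac1j\Big\}.
\]
Since $u_j$ has no $(\delta,\eta)$-path, we have $E_{\e_j}(v_j)>E_{\e_j}(u_j)-\eta$. Hence $d(\mu_{\e_j}(v_j),\mu_{\e_j}(u_j))^2\le\eta$.

By (G1), along a subsequence $v_j\to\Omega$ and $\mu_{\e_j}(v_j)\to\lambda\ge\FF_{\de\Omega}$, with $d(\lambda,\mu')^2\le\eta$. Set $\Omega_\eta:=\Omega$, $\lambda_\eta:=\lambda$, and
\[
h_\eta=h:=1+2\sum_ic_if_i\int f_i\,d(\lambda-\mu').
\]
Then (i) holds by Cauchy--Schwarz. Expanding the square gives
\begin{equation}\label{expand}
J(\lambda')-J(\lambda)=\int h\,d(\lambda'-\lambda)+d(\lambda',\lambda)^2.
\end{equation}

\emph{Step 2: local minimality.} Call a ball \emph{small} if its double lies in $U$ and its radius is at most $r_\delta$, a number fixed below. Let $(\Omega_0,\lambda_0):=(\Omega,\lambda)$. Suppose that, for $i=1,\dots,n$, the pair $(\Omega_i,\lambda_i)$ is obtained from the previous one by a replacement as in (G2) in a small ball $B_i$. We claim that
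\begin{equation}\label{claim}
J(\lambda_i)\le J(\lambda)+\delta/2\ \text{ for all }i\quad\Longrightarrow\quad J(\lambda_n)\ge J(\lambda).
\end{equation}
Let $v_j^0:=v_j$ and let $v_j^i$ be given successively by (G2). It suffices to show that $v_j^i\in\mathcal R_j$ for large $j$.

If $B_i=B_r(x)$, let $\psi_t$ be the truncation to $[-1,1]$ of $\e_j^{-1}(2rt-\operatorname{dist}(x,\cdot))-1$. Then $\psi_0=-1$, $\psi_1=1$ on $B_i$, $\psi_t=-1$ outside $U$, and $E_{\e_j}(\psi_t)\le Cr^2$. The paths $\max\{v_j^{i-1},\psi_t\}$ and $\max\{v_j^i,\psi_t\}$ start at $v_j^{i-1}$ and $v_j^i$, and they end at the same function. By \eqref{lip}, $J_j$ exceeds its initial value along each path by at most $Cr^2$. We fix $r_\delta$ with $Cr_\delta^2<\delta/4$. The claim then follows by induction on $i$.

\emph{Step 3: smoothness.} For $n=1$, \eqref{claim} says that no replacement in a small ball lowers $J$. Taking $\Omega_1=\Omega$ and using \eqref{lip}, we get (ii). Taking $\Omega_1=\Omega\cup B_r$ in a slightly larger ball, we get $\lambda(B_r)\le Cr^2$.

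Now consider a competitor in $B_r$ whose perimeter there is at most $Cr^2$. The last term in \eqref{expand} is then $O(r^4)$. Hence $\Omega$ satisfies the hypothesis of (F1) for the integrand $hF$, and $\de\Omega\cap U$ is a $C^{1,\alpha}$ surface. Along a flow supported in a small ball, the last term in \eqref{expand} is quadratic in time. So this surface is $hF$-stationary, hence smooth.

\emph{Step 4: almost stability.} Let $\varphi\in C_c^\infty(\de\Omega\cap U)$. Extend $\varphi\nu$ to a field $X=X_1+\dots+X_n$, with each $X_i$ supported in a small ball. For small $|t|$ we can apply \eqref{claim} to the sets $T_t^{X_i}\circ\dots\circ T_t^{X_1}(\Omega)$. If $\lambda(t)$ is the last measure in this chain, then $J(\lambda(t))$ has a local minimum at $t=0$. By \eqref{expand},
\[
Q_{hF}(\varphi)+2\sum_ic_i\Big(\frac d{dt}\Big|_{t=0}\int f_i\,d\lambda(t)\Big)^2\ge0.
\]
Write $f_iF=(f_i/h)hF$. Since the surface is $hF$-minimal, only the derivative of $f_i/h$ contributes to the first variation. So the $i$-th derivative above is at most $C\|f_i\|_{C^1}\int|\varphi|$ in absolute value. The area is bounded in terms of $\omega$, so $Q_{hF}(\varphi)\ge-Cc_0\int\varphi^2$. This proves (iii) if $c_0$ is small.
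\end{proof}

The following statement contains Theorem \ref{intro:minmax}.

\begin{theorem}\label{thm:minmax}
The critical set of any optimal sequence contains a tight measure $\mu$ with $\mu\res N^\circ=k\FF_\Gamma$. Here $\Gamma$ is $F$-minimal and properly embedded in $N^\circ\setminus Z$, the set $Z$ is closed and discrete in $N^\circ$, and $k$ is a locally constant positive integer. Moreover:
\begin{enumerate}
\item[(a)] $\Gamma$ is almost stable in at least one annulus of every admissible $3^{2p+1}$-tuple;
\item[(b)] if $F$ is $60$-pinched, one can take $Z=\emptyset$, and then $k$ is even on each compact one-sided component of $\Gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\mu$ from Proposition \ref{prop:pitts}. For each $x\in N^\circ$ there is $r(x)>0$ such that $\mu$ is almost minimizing in $\An(x,r',r)$ whenever $r\le r(x)$. Otherwise we could form an admissible tuple of annuli in each of which $\mu$ is reducible.

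By Proposition \ref{prop:reg}, $\mu$ has the required form in $B_{r(x)}(x)\setminus\{x\}$, and $\Gamma$ is almost stable there. Since $\mu$ has no interior atoms, this proves the first assertion. Proposition \ref{prop:reg} also gives (a). In the pinched case, Theorem \ref{thm:rem} removes the points of $Z$.

Finally, let $\Gamma'$ be a compact one-sided component. Choose an annulus $U$ meeting $\Gamma'$ in which $\mu$ is almost minimizing. Along a subsequence, $\Omega_\eta\to\Omega_0$ in $L^1(N)$, with $\FF_{\de\Omega_0}\le\mu$. So $1_{\Omega_0}$ is locally constant in $N^\circ\setminus\Gamma$. It cannot jump across $\Gamma'$, because a punctured tubular neighborhood of $\Gamma'$ is connected. Near a point of $\Gamma'\cap U$, the boundary of $\Omega_\eta$ consists of $k$ sheets. Hence $k$ is even.
\end{proof}

\section{Existence of infinitely many $F$-minimal surfaces}

We now prove Theorem \ref{intro:yau}. In this section $F$ is $60$-pinched, and a \emph{minimal surface} is a closed connected embedded $F$-minimal surface. We assume by contradiction that $M$ contains only finitely many.

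\subsection{The core}
A \emph{side} of a minimal surface $\Gamma$ is a component $\Sigma$ of its unit normal bundle. Its area is $\FF(\Gamma)$ if $\Gamma$ is two-sided, and $2\FF(\Gamma)$ otherwise.

\begin{lemma}\label{lem:collar}
Each side has a collar $\Sigma\times[0,t_0]$, with coordinates $(x,t)$ and $\Sigma=\{t=0\}$, with the following properties. After replacing $(F,m)$ by a pair $(F/h,hm)$, we have $m=a(x,t)\,dx\,dt$ and
\begin{equation}\label{adapted}
F(dt)=1,\qquad F(\xi+\tau\,dt)\ge|\tau|\quad\text{for }\xi\in T^*\Sigma.
\end{equation}
Moreover $\de_ta=0$ at $t=0$, and either $\de_ta>0$ for all $t>0$ or $\de_ta<0$ for all $t>0$.
\end{lemma}

We call the side \emph{contracting} in the first case and \emph{expanding} in the second.

\begin{proof}
Let $\varphi>0$ be the first eigenfunction of the Jacobi operator on $\Sigma$. If its eigenvalue is nonzero, the graphs of $t\varphi$ have $F$-mean curvature of one strict sign for small $t>0$.

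If the eigenvalue is zero, the implicit function theorem gives a smooth family of graphs of $t\varphi+O(t^2)$ with $F$-mean curvature $c(t)\varphi$. For small $t>0$ these graphs are disjoint and embedded in $M$. By our finiteness assumption, $c(t)\ne0$ on some interval $(0,t_0]$.

In both cases the graphs foliate a collar. Trivialize the foliation along the transversal field $DF(dt)$, and take $h=F(dt)$. This gives \eqref{adapted}. The first variation of a leaf in the direction $\zeta(x)\de_t$ is then $\int\zeta\,\de_ta\,dx$, so $\de_ta$ has the sign of its $F$-mean curvature.
\end{proof}

A \emph{domain} is a component of the compact manifold obtained by cutting $M$ along a possibly empty family of disjoint minimal surfaces. Its boundary components are sides. Consider the domains whose boundary components are all contracting; $M$ is one of them. Among these, let $N$ be one with the fewest minimal surfaces in its interior. Let $\alpha$ be the largest area of a component of $\de N$, with $\alpha:=0$ if $\de N=\emptyset$.

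\begin{lemma}\label{lem:core}
Any two minimal surfaces in $N^\circ$ intersect, and each of their sides has area greater than $\alpha$.
\end{lemma}

\begin{proof}
By the choice of $N$, no minimal surface in $N^\circ$ has only contracting sides.

Let $N'$ be a domain obtained by cutting $N$ further, and let $B$ be an expanding component of $\de N'$. We claim that
\begin{equation}\label{cut}
\text{all components of $\de N'\setminus B$ are contracting, and }\FF(\de N'\setminus B)<\FF(B).
\end{equation}
Extend $N'$ by outer collars, pulling back $F$ from $M$. Minimize $\FF(\de\Omega)$ among sets which contain the outer collar of $B$ and avoid the other outer collars.

The obstacles are smooth, so they are calibrated by fields of bounded divergence. Thus enforcing the constraints on a competitor in $B_r$ costs at most $Cr^3$. By (F1), the boundary $\Gamma$ of a minimizer is a $C^{1,\alpha}$ surface. Where $\Gamma$ touches $\de N'$, it is a graph over $\de N'$ and a weak supersolution. By the strong maximum principle it then contains that boundary component. So each component of $\Gamma$ is either a component of $\de N'$ or a two-sided minimal surface in the interior.

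No side of $\Gamma$ facing the interior of $N'$ is expanding, since moving along its collar would lower the area. Hence $\Gamma$ has no interior component, and $\Gamma\ne B$. As $N'$ is connected, $\Gamma=\de N'\setminus B$. Since $B$ is a competitor but not a minimizer, \eqref{cut} follows.

Next, suppose that a minimal surface in $N^\circ$ has one contracting and one expanding side. If it separates $N$, the component on the contracting side contradicts the choice of $N$. If it does not, \eqref{cut} says that its two sides have different areas, which is absurd. So all sides of minimal surfaces in $N^\circ$ are expanding.

If two such surfaces were disjoint, cutting along both would give a domain with two expanding boundary components, contrary to \eqref{cut}. Finally, cut along one surface. Apply \eqref{cut} to the piece containing the largest component of $\de N$. This gives the area bound, since the sides of a surface have equal areas.
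\end{proof}

Let $\alpha_1,\dots,\alpha_n>\alpha$ be the areas of the sides of the minimal surfaces in $N^\circ$, and set
\[
\mathcal Z:=\{0\}\cup\alpha_1\N\cup\dots\cup\alpha_n\N.
\]

\subsection{The case without boundary}
Suppose that $N=M$. By Theorem \ref{thm:minmax} and Lemma \ref{lem:core}, $\omega_p\in\mathcal Z$ for every $p$. We claim that $\omega_p<\omega_{p+1}$.

Assume that $\omega_p=\omega_{p+1}$, and let $B$ be a ball disjoint from all minimal surfaces. Apply Lemma \ref{lem:LS} with $I(u)=\int_Bu\,dm$ and $\delta=m(B)/2$ to an optimal sequence for $\omega_{p+1}$. The result is an optimal sequence for $\omega_p$. By (G1), every measure in its critical set gives positive mass to $B$. This contradicts Theorem \ref{thm:minmax}.

Since $\mathcal Z\cap[0,z]$ has at most $Cz+1$ elements, the claim gives $\omega_p\ge cp-C$. This contradicts Lemma \ref{lem:growth}.

\subsection{The case with boundary}
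Suppose now that $\de N\ne\emptyset$. Normalize $(F,m)$ on $N$ so that \eqref{adapted} holds in disjoint collars of the boundary components. Choose a metric which is a product in these collars. Attach $\de N\times(-\infty,0]$ with the product metric, and call $s$ the coordinate extending $t$.

For small $\rho>0$, choose a smooth function $\theta$ on $(-\infty,t_0]$ with
\[
\theta(s)=s\ \text{ for }s\ge\rho,\qquad0<\theta'\le1,\qquad\theta(s)\to0\ \text{ as }s\to-\infty.
\]
Let $N_{\rho,\ell}:=N\cup(\de N\times[-\ell,0])$. On its ends $\de N\times[-\ell,t_0]$ we use the norm and density
\[
F(x,\theta(s);\xi+\tau\,dt)\quad\text{for the covector }\xi+\tau\,ds,\qquad e^{\psi(s)}a(x,\theta(s))\,dx\,ds.
\]
Here $\psi\le0$ is smooth and nondecreasing, vanishes for $s\ge-\ell+1$, and has $\psi'(-\ell)$ so large that $\beta_{\de_s}<0$ on $\{s=-\ell\}$. Elsewhere we keep $(F,m)$.

The new integrand is $60$-pinched, satisfies \eqref{adapted} with $s$ in place of $t$, and agrees with the old one away from $\{s<\rho\}$. Its density is strictly increasing in $s$. Evaluating the graph equation at a maximum point, we see that
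\begin{equation}\label{mp}
\text{$s$ has no local maximum on a critical surface in the ends.}
\end{equation}

\begin{lemma}\label{lem:cyl}
The numbers $z_p(\rho):=\limsup_{\ell\to\infty}\omega_p(N_{\rho,\ell})$ satisfy $z_{p+1}(\rho)\ge z_p(\rho)+\alpha$. Moreover, with $C$ independent of $p,\rho,\ell$,
\[
\omega_p(N_{\rho,\ell})\le(\alpha+C\rho)p+Cp^{1/3}.
\]
\end{lemma}

\begin{proof}
Let $\Sigma$ be a component of $\de N$ of area $\alpha$. Let $D:=\Sigma\times(-\ell-\Lambda,-\ell)$, a subset of $N_{\rho,\ell+\Lambda+1}$, and let $I(u):=\int_Du\,a(x,0)\,dx\,ds$. By Lemma \ref{lem:LS}, each $(p+1)$-sweepout of $N_{\rho,\ell+\Lambda+1}$ contains a function with $|I|<\e$ whose energy in $N_{\rho,\ell}$ is at least the corresponding $c_p(\e)$. By (G1),
\[
\omega_{p+1}(N_{\rho,\ell+\Lambda+1})\ge\omega_p(N_{\rho,\ell})+\FF_{\de\Omega}(D)
\]
for a set $\Omega$ such that $f(s):=\alpha^{-1}\int_\Sigma1_\Omega(x,s)a(x,0)\,dx$ has mean value $\frac12$.

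Suppose that $\FF_{\de\Omega}(D)\le\alpha$. The isoperimetric inequality on $\Sigma$ gives $\int\min\{f,1-f\}\,ds\le C$. So for any $\delta>0$, if $\Lambda$ is large, both $\{f<\delta\}$ and $\{f>1-\delta\}$ have positive measure. By \eqref{adapted} and $a(x,\theta)\ge a(x,0)$, we get $\FF_{\de\Omega}(D)\ge\alpha\int|f'|\ge(1-2\delta)\alpha$. Letting $\ell\to\infty$ and then $\delta\to0$ proves the first claim.

For the second claim we use the polynomial sweepouts of \cite{Guaraco,GG}. Let $q$ solve $q'=\sqrt{2W(q)}$ with $q(0)=0$. For $P\in\mathbb S^p$ and $y\in\R$, let $d_P(y)$ be the distance from $y$ to the complex zeros of $P$, and set
\[
v_P(y):=\operatorname{sgn}P(y)\,q(d_P(y)/\e).
\]
The map $P\mapsto v_P$ is odd. It is continuous into $H^1_{loc}(\R)$, since the derivatives are uniformly bounded and converge a.e.\ when $P$ converges. As $W\circ q$ decreases on $[0,\infty)$, we have
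\[
\frac\e2(v_P')^2+\frac{W(v_P)}\e\le\sum_{P(z)=0}\frac2\e W\Big(q\Big(\frac{|y-\operatorname{Re}z|}\e\Big)\Big).
\]
The right-hand side has integral at most $p$.

On the part $\{s\le\rho\}$ of the $i$-th end we use the function $v_P(s+i(\ell+1))$. These intervals of $\R$ are disjoint and the leaves have area at most $\alpha+C\rho$. So the total energy is at most $(\alpha+C\rho)p$. On the rest we use the function $u_P$ given by Lemma \ref{lem:growth} for $N$. Interpolating linearly in $\{\rho-\e<s<\rho\}$ costs at most $C$, since all gradients are bounded by $C/\e$.
\end{proof}

The next lemma shows that the min-max surfaces do not reach the modified region.

\begin{lemma}\label{lem:noentry}
Given $L$ and $C_0$, there is $\rho_0>0$ with the following property. Let $\rho<\rho_0$, and let $\Gamma$ be a closed connected critical surface in $N_{\rho,\ell}$ with area at most $C_0$, disjoint from $\{s\le-\ell+1\}$, where $\ell\ge3$. Suppose that $\Gamma$ is almost stable in at least one annulus of every admissible $L$-tuple. Then $\Gamma$ is disjoint from $\{s\le\rho\}$.
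\end{lemma}

\begin{proof}
Suppose that $\rho_j\to0$ and that such surfaces $\Gamma_j$ meet $\{s\le\rho_j\}$ in the end attached to $\Sigma$. By \eqref{mp} and connectedness, $\Gamma_j$ meets every level $s\in[\rho_j,t_0)$ of this end.

\emph{Step 1: a limit surface.} Consider the annuli with rational radii and centers in a countable dense set. Pass to a subsequence such that, for each of them, $\Gamma_j$ is either eventually almost stable in it or eventually not.

Then each $x\in N$, including each $x\in\de N$, has a radius $r(x)$ with the following property: for $r'<r\le r(x)$, the surfaces $\Gamma_j$ are eventually almost stable in $\An(x,r',r)$. Otherwise, by slightly enlarging the exceptional annuli, we would find an admissible $L$-tuple violating the hypothesis for large $j$.

Cover $N$ by finitely many of the balls $B_{r(x)}(x)$ and apply Proposition \ref{prop:cpt}. For small $c>0$, a subsequence of $\Gamma_j$ converges smoothly in $\Sigma\times(0,c)$ to a properly embedded $F$-minimal surface $\Gamma_\infty$. This surface has finite area and meets every level. It is also almost stable in the upper half of some ball $B$ centered on $\Sigma$.

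\emph{Step 2: $\Sigma$ has zero capacity in $\Gamma_\infty$.} In the original collar write $\Phi(x,t;\xi,\tau):=aF(\xi+\tau\,dt)$ and $\Theta:=\Phi-\tau\de_\tau\Phi$. By \eqref{adapted}, $D_\xi\Phi=0$ at $\xi=0$ for every $t$. Also $|\de_ta|\le Ct$. Using convexity for the first inequality, we get on unit covectors
\[
\Theta\ge\Phi(\xi,\tau)-\Phi(0,\tau)\ge c_1|\xi|^2,\qquad\de_t\Phi\le C_1(t+\Theta).
\]
Let $t=\theta(s)$. The first variation of $\Gamma_j$ along $G(t)\de_s$ gives
\[
\int_{\Gamma_j}\theta'\,\big(G'\Theta+G\,\de_t\Phi\big)=0.
\]
Take $G(t):=e^{-C_1t}\big(\max\{t,\sigma\}^{-1}-c^{-1}\big)^+$, with $\sigma>\rho_j$. Since $tG\le1$, $\theta'\le1$ and $|\xi|=|\nabla s|$, we obtain
\[
\int_{\Gamma_j\cap\{\sigma<s<c\}}\frac{|\nabla s|^2}{s^2}\le C,
\]
with $C$ independent of $j$ and $\sigma$. Thus $\int_{\Gamma_\infty}|\nabla s|^2s^{-2}<\infty$. Hence the functions $\zeta_\sigma:=\min\{(s/\sigma-1)^+,1\}$ satisfy $\int_{\Gamma_\infty}|\nabla\zeta_\sigma|^2\to0$ as $\sigma\to0$.

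\emph{Step 3: conclusion.} Extend the original collar to $\Sigma\times(-c,c)$, pulling back $F$ from $M$. Let $V$ be the multiplicity-one varifold of $\Gamma_\infty$ in this manifold. Multiplying test fields by $\zeta_\sigma$, we see that $V$ is $F$-stationary. Its support lies in $\{s\ge0\}$ and touches $\Sigma$. By (F2), it contains $\Sigma$.

Using $\zeta_\sigma$ in \eqref{stab}, we get $\int_{\Gamma_\infty\cap B'}|S|^2<\infty$ in a smaller ball $B'$ concentric with $B$. Using $\zeta_\sigma$ once more, we see that the isotropic first variation of $V$ is in $L^2(\|V\|)$ in $B'$. By (F3), $V$ has density at least $1$ at all points of $\Sigma\cap B'$. Hence $\|V\|(\Sigma)>0$, which is absurd because $\Gamma_\infty$ is disjoint from $\Sigma$.
\end{proof}

\begin{proposition}\label{prop:quant}
For each $p$ we have $z_p(\rho)\in\mathcal Z$ for all sufficiently small $\rho$.
\end{proposition}

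\begin{proof}
Apply Theorem \ref{thm:minmax} in $N_{\rho,\ell}$ to obtain $\mu$ and $\Gamma$, with $Z=\emptyset$. By Lemma \ref{lem:cyl}, the mass of $\mu$ is bounded independently of $\rho$ and $\ell$. So Lemma \ref{lem:lower} shows that, for large $\ell$, each end contains a level in $(-\ell+2,-2)$ which misses $\Gamma$.

By \eqref{mp}, $\Gamma$ has no points below these levels, so it is compact. Now test tightness with $\chi(s)\de_s$, where $\chi=1$ near $-\ell$ and $\chi=0$ for $s\ge-\ell+1$. Since $\beta_{\de_s}<0$ on $\de N_{\rho,\ell}$, we get $\mu(\de N_{\rho,\ell})=0$.

For small $\rho$, Lemma \ref{lem:noentry} shows that every component of $\Gamma$ is a minimal surface in $N^\circ$ for the original integrand. By Lemma \ref{lem:core} there is at most one component. By Theorem \ref{thm:minmax}(b), $\omega_p(N_{\rho,\ell})\in\mathcal Z$. Since $\mathcal Z$ is closed, we conclude by letting $\ell\to\infty$.
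\end{proof}

\begin{proof}[End of the proof of Theorem \ref{intro:yau}]
By Lemma \ref{lem:cyl} and Proposition \ref{prop:quant}, $\mathcal Z\ne\{0\}$. Let $\alpha_*:=\min_i\alpha_i$ and $\delta:=(\alpha_*-\alpha)/4>0$.

Consider the numbers $T$ with $\operatorname{dist}(T,\alpha_i\mathbb Z)<\delta$ for all $i$. They are the return times of a linear flow on a torus to a neighborhood of the origin, so they meet every interval of some fixed length. For each of them, the interval $(T+\delta,T+\alpha_*-\delta)$ has length $\alpha+2\delta$ and misses $\mathcal Z$.

Now let $z_1<\dots<z_P$ be elements of $\mathcal Z$ with $z_{p+1}-z_p\ge\alpha$. The interval $[z_1,z_P]$ has length at least $(P-1)\alpha$, so it contains at least $cP-C$ disjoint gaps of the above kind. An interval $[z_p,z_{p+1}]$ containing $l$ of these gaps has length at least $\alpha+2\delta l$. Therefore
\[
z_P\ge(\alpha+c')P-C,
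\]
where $c'>0$ and $C$ depend only on $\alpha,\alpha_1,\dots,\alpha_n$.

For given $P$ and small $\rho$, this applies to $z_1(\rho),\dots,z_P(\rho)$. Lemma \ref{lem:cyl} then gives
\[
(\alpha+c')P-C\le(\alpha+C\rho)P+CP^{1/3}.
\]
Letting $\rho\to0$ and then $P\to\infty$, we reach a contradiction.
\end{proof}

\end{document}
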